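# A short proof of Hölder continuity and injectivity of optimal maps under the weak Ma–Trudinger–Wang condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Figalli, Kim and McCann that optimal maps for (A3w) costs are injective and locally Hölder continuous, with an exponent independent of the cost. Both conclusions follow from one inequality for the duality gap, which we prove by comparing the masses of two convex sets with those of three homothetic copies. The only external result used, beyond basic real analysis, is Kantorovich duality. The proof does not need strong $c$-convexity, works up to the boundary, and gives an explicit exponent.

## 1. Introduction

Let $U,V\subset\mathbb R^n$ be bounded open sets with closures $X,Y$. Let $c$ be a cost on $X\times Y$, and put $b=-c$. Subscripts on $b$ denote derivatives. We use the following hypotheses of [FKM].

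- **(B0)** $b\in C^4(X\times Y)$.
- **(B1)** For all $x\in X$ and $y\in Y$, the maps $b_y(\cdot,y):X\to\mathbb R^n$ and $b_x(x,\cdot):Y\to\mathbb R^n$ are diffeomorphisms onto their ranges.
- **(B2)** For all $x\in X$ and $y\in Y$, the sets $b_y(U,y)$ and $b_x(x,V)$ are convex.
- **(B3) = (A3w)** Suppose $b_y(x(s),y(0))$ is affine in $s$ and $b_x(x(0),y(t))$ is affine in $t$. Then, at $s=t=0$,
$$\partial_s\partial_t\, b(x(s),y(t))=0\quad\Longrightarrow\quad \partial_s^2\partial_t^2\, b(x(s),y(t))\ge0 .$$

Let $\mu=f\,dx$ and $\nu=g\,dy$ be probability measures on $U$ and $V$. An *optimal map* minimizes $\int c(x,G(x))\,d\mu$ among Borel maps with $G_\#\mu=\nu$.

**Theorem.** *Assume (B0)–(B3) and $f\in L^\infty(U)$. Let $W\subset X$ be nonempty and relatively open, and suppose that*
$$0<\lambda_1\le f\le\Lambda_1\ \text{ a.e. on }W,\qquad 0<\lambda_2\le g\le\Lambda_2\ \text{ a.e. on }V .$$
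*Put*
$$\omega=\frac{\Lambda_1\Lambda_2}{\lambda_1\lambda_2},\qquad \alpha=\frac1{192\,n\,144^n\,\omega}.$$
*Then there is an optimal map $G:X\to Y$ whose restriction to $W$ is a homeomorphism onto a relatively open subset of $Y$. This restriction and its inverse are locally Hölder continuous with exponent $\alpha$.*

This contains the main theorem of [FKM], their Theorem 2.1. That theorem assumes (B0)–(B3), *strong* convexity of the sets in (B2), and
$$f(x)/g(y)\in L^\infty(U\times V),\qquad g(y)/f(x)\in L^\infty(U'\times V)$$
for an open set $U'\subset U$. It concludes that $G$ is injective and locally Hölder continuous on $U'$, with an exponent depending only on $n$ and $L=\|\log(f/g)\|_{L^\infty(U'\times V)}$. To recover it, take $W=U'$ and let $\lambda_i,\Lambda_i$ be the essential infima and suprema. Then $\Lambda_1/\lambda_2\le e^L$ and $\Lambda_2/\lambda_1\le e^L$, so $\omega\le e^{2L}$.

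### Previous results

For the quadratic cost, interior and global Hölder continuity are due to Caffarelli [C1, C2]. The curvature condition comes from Ma, Trudinger and Wang [MTW, TW]. Loeper [Lo] showed that (A3w) is necessary for continuity. Under the strict form of the condition he also proved Hölder continuity, and Liu [Li] found the sharp exponent. A version up to the boundary under the strict condition is given in [HW, Theorem 5.1].

Under (A3w), the theorem of [FKM] was followed by several other proofs.

- Vétois [Ve] gave an alternative proof of continuity and injectivity.
- Guillen and Kitagawa [GK] proved continuity and injectivity for $C^3$ costs without strong $c$-convexity, assuming that both supports are compactly contained in the domain of the cost.
- Chen and Wang [CW] proved strict $c$-convexity and interior $C^{1,\alpha}$ regularity of the potential without strong $c$-convexity. They assume either that the support of the source is compactly contained in a larger domain where (A3w) holds, or that $2\le n\le4$. Theirs is the shortest earlier treatment I know of. Rankin [R] extended their approach to generated Jacobian equations.

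The recent preprint [O] treats a different setting, the squared distance on a closed manifold, where the difficulty is the cut locus.

The proofs on domains follow Caffarelli's scheme. One proves Alexandrov-type estimates on sections, excludes extreme points of a nontrivial contact set by tilting the supporting function, and treats the boundary separately. Hölder continuity is deduced afterwards. In [FKM] this requires John's lemma, two Alexandrov estimates, $c$-cones, a separate theorem on supporting hyperplanes of convex bodies, and a theorem that interior and boundary points are not mixed.

### What is new

The proof below uses none of those tools and no extreme-point argument. Let $D\ge0$ be the duality gap. For two pairs $(x_0,y_0)$, $(x_1,y_1)$ in its zero set, we prove directly that
$$D(x_0,y_1)\le K\,D(x_1,y_0).\tag{1}$$
This is a form of the engulfing property of [GH], which in [FKM] is reached only after strict $c$-convexity is known. Here it comes first. Moreover, only $x_0$ has to lie in $W$, while $x_1$ may be anywhere in $X$. For this reason (1) gives injectivity as well as Hölder continuity.

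The new step is Proposition 3, together with this use of it. To my knowledge, two features of the statement are also new under (A3w):

- Strong $c$-convexity is removed in every dimension without extending the cost to larger domains.
- The result holds up to the boundary. For $W=X$, the map $G$ is a bi-Hölder homeomorphism of $\overline U$ onto $\overline V$.

The supporting lemmas rest on known ideas, and we prove them in full. Lemma 1 is a form of the quantitative quasiconvexity of [GK]. Its proof is the differential inequality argument for Loeper's maximum principle; see [KM, Vi, GK]. Convexity of sections was observed in [FKM] and [Li]. The differential inequality in Lemma 4 is that of Forzani and Maldonado [FM], also used in [FKM]. For the quadratic cost, Jhaveri and Savin [JS] compare masses of dilated convex sets in source and target to obtain an Alexandrov estimate.

## 2. Notation and two lemmas

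### The duality gap

Kantorovich duality [Vi, Theorem 5.10] provides an optimal coupling $\gamma$ of $\mu$ and $\nu$, and functions
$$u(x)=\max_{y\in Y}\,[b(x,y)-v(y)],\qquad v(y)=\max_{x\in X}\,[b(x,y)-u(x)],$$
such that $\gamma$ is concentrated on the zero set $\Gamma$ of
$$D(x,y):=u(x)+v(y)-b(x,y)\ge0 .$$
The functions $u,v,D$ are Lipschitz, and $\Gamma$ is compact.

Call $x$ and $y$ *partners* if $(x,y)\in\Gamma$. Every point of $X$ or $Y$ has a partner, because the maxima are attained. Since $\gamma(\Gamma)=1$, Borel sets $E\subset X$ and $F\subset Y$ obey **mass balance**:

- If all partners of points of $E$ lie in $F$, then $\mu(E)\le\nu(F)$.
- If all partners of points of $F$ lie in $E$, then $\nu(F)\le\mu(E)$.

If $u$ is differentiable at $x\in U$, any partner $y$ satisfies $b_x(x,y)=\nabla u(x)$, and is therefore unique by (B1). Let $G(x)$ be a Borel choice of partner for each $x\in X$, for instance the lexicographically least. Then $\gamma=(\mathrm{id},G)_\#\mu$, so $G$ is an optimal map.

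### Charts

We call $b_y(\cdot,y)$ the *$y$-chart* of $X$, and $b_x(x,\cdot)$ the *$x$-chart* of $Y$. By (B0), (B1) and compactness, the charts are $C^3$ and uniformly bi-Lipschitz. Their Jacobian $J=|\det b_{xy}|$ is continuous and positive on $X\times Y$.

By (B2), $X$ and $Y$ are convex bodies in every chart. In particular $\partial U$ and $\partial V$ are null sets. The phrase "$(1-t)a+tz$ in the $y$-chart" means the point of $X$ whose coordinates are this combination of the coordinates of $a$ and $z$. We use the same convention for sets. Distances are measured in the original coordinates unless stated otherwise.

Hypotheses (B0)–(B3) are symmetric in $x$ and $y$. So each lemma below has a *mirror version* with the two variables exchanged.

### The use of (A3w)

Write $r_+=\max(r,0)$.

**Lemma 1.** *There is a constant $C_0$, depending only on $b,X,Y$, with the following property. Let $y,\bar y\in Y$ and $a,z\in X$. Put $x(s)=(1-s)a+sz$ in the $\bar y$-chart, and*
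$$\phi(s)=D(x(s),\bar y)-D(x(s),y).$$
*If $M\ge e^{C_0|a-z|}$ and $0<t<1$, then*
$$\phi(t)-\phi(0)\le M\,\frac t{1-t}\,\big(\phi(1)-\phi(t)\big)_+ .\tag{2}$$

*Proof.* We first rewrite (B3). Let $x(r)$ be any $C^2$ curve, passing through a point $x$ with velocity $\xi$ and acceleration $\zeta$. Let $y(t)$ satisfy $\frac d{dt}b_x(x,y(t))=\eta$, a constant vector. At the point $x$,
$$\partial_r^2\,b(x(r),y(t))=b_{xx}(x,y(t))[\xi,\xi]+b_x(x,y(t))\cdot\zeta ,$$
and the last term is affine in $t$. Hence
$$\partial_t\partial_r b=\xi\cdot\eta,\qquad \partial_t^2\partial_r^2b=\frac{d^2}{dt^2}\,b_{xx}(x,y(t))[\xi,\xi]=:\mathfrak S_{x,y(t)}(\xi,\eta).$$
The form $\mathfrak S$ is quadratic in each of $\xi$ and $\eta$, with coefficients continuous on $X\times Y$. By (B3) and continuity, $\mathfrak S\ge0$ whenever $\xi\cdot\eta=0$. For unit vectors, replacing $\eta$ by $\eta-(\xi\cdot\eta)\xi$ changes $\mathfrak S$ by at most $C|\xi\cdot\eta|$. By homogeneity,
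$$\mathfrak S(\xi,\eta)\ge-C\,|\xi|\,|\eta|\,|\xi\cdot\eta|\qquad\text{for all }\xi,\eta.\tag{3}$$

Now take $x(\cdot)$ as in the statement, so that $\phi(s)=b(x(s),y)-b(x(s),\bar y)+\text{const}$. Fix $s$, and let $y(t)=(1-t)\bar y+ty$ in the $x(s)$-chart. Then
$$\xi=\dot x(s),\qquad \eta=b_x(x(s),y)-b_x(x(s),\bar y),\qquad \xi\cdot\eta=\phi'(s),$$
with $|\xi|\le C|a-z|$ and $|\eta|\le C$.

Put $k(t)=\partial_r^2\,b(x(r),y(t))|_{r=s}$. Since $b_y(x(r),\bar y)$ is affine in $r$, we have $k'(0)=0$. By (3),
$$\phi''(s)=k(1)-k(0)=\int_0^1(1-t)\,k''(t)\,dt\ge-\kappa\,|\phi'(s)|,\qquad \kappa:=C_0|a-z| .$$
So $e^{\kappa s}\phi'(s)$ is nondecreasing wherever it is positive, and once positive it stays positive. Thus $\phi'(r)\le M\,\phi'(s)_+$ for $r<s$. The mean value theorem on $[0,t]$ and on $[t,1]$ gives (2). ∎

We take $C_0$ large enough for the mirror version too.

**Lemma 2.** *Each section $\{x\in X: D(x,\bar y)\le h\}$, $h\ge0$, is convex in the $\bar y$-chart. Moreover, let $x=(1-t)a+tz$ in that chart, with $0<t<1$, and let $M\ge e^{C_0|a-z|}$. Then every partner $y$ of $x$ satisfies*
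$$D(a,y)\le D(a,\bar y)+M\,\frac t{1-t}\,D(z,\bar y).\tag{4}$$

*Proof.* Apply Lemma 1 with a partner $y$ of $x$. We have
$$\phi(0)=D(a,\bar y)-D(a,y),\qquad\phi(t)=D(x,\bar y),\qquad\phi(1)\le D(z,\bar y).$$
Therefore
$$D(a,y)+D(x,\bar y)\le D(a,\bar y)+M\,\frac t{1-t}\,\big(D(z,\bar y)-D(x,\bar y)\big)_+ .$$
Since $D\ge0$, this implies (4). It also shows that if $D(x,\bar y)>D(z,\bar y)$, then $D(x,\bar y)\le D(a,\bar y)$. This is the convexity of sections. ∎

## 3. The main inequality

Fix $(x_0,y_0),(x_1,y_1)\in\Gamma$. In this section, convex combinations and volumes $|\cdot|$ are taken **in the $y_0$-chart on $X$ and in the $x_1$-chart on $Y$**. The densities of $\mu$ and $\nu$ in these charts are
$$\tilde f=f/J(\cdot,y_0),\qquad \tilde g=g/J(x_1,\cdot).$$

Given $h>2D(x_1,y_0)$, $0<\delta\le\frac13$ and $M\ge1$, put $H=Mh/\delta$ and $\tau=\delta/(4M^2)$. Define
$$S=\{x\in X:D(x,y_0)\le h\},\qquad T=\{y\in Y:D(x_1,y)\le H\},$$
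$$E=(1-2\delta)x_0+\delta x_1+\delta S .$$
By Lemma 2 and its mirror version, $S$ and $T$ are convex. They contain relative neighbourhoods of $x_0$ and $y_1$ respectively, so they have positive volume. Also $x_0,x_1\in S$ and $y_0,y_1\in T$, and hence $E\subset S$.

**Proposition 3.** *Suppose that*

*(a) $M\ge e^{C_0\operatorname{diam}S}$ and $M\ge e^{C_0\operatorname{diam}T}$;*

*(b) with essential suprema and positive essential infima,*
$$\frac{\sup_S\tilde f}{\inf_E\tilde f}\cdot\frac{\sup_T\tilde g}{\inf_T\tilde g}\le R<\infty .$$

*Then $D(x_0,y_1)\le Kh/2$, where $K=2nR\,\delta^{-n}\tau^{-n-1}$.*

The idea is that $E$ is sent into the part of $T$ where $D(x_0,\cdot)\le H$, and carries a definite fraction of the mass of $T$. If $D(x_0,y_1)$ were much larger than $H$, that part would lie in a thin shell of $T$, which has too little mass.

*Proof.* **Step 1. Every partner $y$ of a point of $E$ satisfies $y\in T$ and $D(x_0,y)\le H$.**

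Let $x\in E$ and $i\in\{0,1\}$. In the definition of $E$, the point $x_i$ has weight at least $\delta$. So $x=\delta x_i+(1-\delta)z$ for some $z\in S$. By (4),
$$D(x_i,y)\le \frac h2+M\,\frac{1-\delta}\delta\,h\le H .$$
The cases $i=1$ and $i=0$ are the two claims.

**Step 2. Every partner $x$ of a point of $F:=(1-\tau)y_0+\tau T$ lies in $S$.**

Write the point of $F$ as $(1-\tau)y_0+\tau z$ with $z\in T$. The mirror version of (4) gives
$$D(x,y_0)\le D(x_1,y_0)+M\,\frac\tau{1-\tau}\,D(x_1,z)\le\frac h2+2M\tau H=h .$$

**Step 3. Mass balance.**

Put
$$\sigma=\frac{(\delta\tau)^n}{2nR}\in(0,1),\qquad T'=\sigma y_1+(1-\sigma)T .$$
Both $F$ and $T'$ lie in $T$, and
$$|E|=\delta^n|S|,\qquad |F|=\tau^n|T|,\qquad |T\setminus T'|=\big(1-(1-\sigma)^n\big)|T|\le n\sigma|T| .$$
Step 2 gives $\mu(S)\ge\nu(F)\ge\tau^n|T|\inf_T\tilde g$. Hence, by (b),
$$\mu(E)\ \ge\ \delta^n\,\frac{\inf_E\tilde f}{\sup_S\tilde f}\,\mu(S)\ \ge\ \frac{(\delta\tau)^n}R\,|T|\sup_T\tilde g\ =\ 2n\sigma\,|T|\sup_T\tilde g\ >\ \nu(T\setminus T').$$
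So some point of $E$ has a partner $y\notin T\setminus T'$. By Step 1, $y\in T'$ and $D(x_0,y)\le H$.

**Step 4. Conclusion.**

Write this point as $y=\sigma y_1+(1-\sigma)z$ with $z\in T$. Put
$$y(s)=(1-s)y_1+sz,\qquad \phi(s)=D(x_1,y(s))-D(x_0,y(s)).$$
Then $\phi(0)=-D(x_0,y_1)$, $\phi(1-\sigma)\ge-H$ and $\phi(1)\le H$. The mirror version of (2), with $t=1-\sigma$, gives
$$D(x_0,y_1)\le H+M\,\frac{1-\sigma}\sigma\,2H\le\frac{2MH}\sigma=\frac h{2\tau\sigma}=\frac{Kh}2 .\qquad∎$$

## 4. From the inequality to a Hölder estimate

A *cell* is a compact subset of $X$ or $Y$ that has nonempty interior and is convex in some chart. The sets $X$ and $Y$ are cells. Intersecting them with closed balls in a chart shows that every point has arbitrarily small relative neighbourhoods that are cells.

**Lemma 4.** *Let $N\subset X$ be a cell and let $K>1$. There is a constant $C$ with the following property. Let $(x_0,y_0),(x_1,y_1)\in\Gamma$ with $x_0,x_1\in N$, and suppose that*
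$$D(x,y_i)\le K\,D(x_i,y)\qquad\text{for }i=0,1\text{ and all }(x,y)\in\Gamma\text{ with }x\in N.\tag{5}$$
*Then $|y_0-y_1|\le C|x_0-x_1|^{1/K}$.*

*Proof.* Put $\beta=1/K<1$. Use as coordinates on $X$ a chart in which $N$ is convex. This changes distances by bounded factors. In these coordinates $b_{xx}$ is still bounded, and $|y-y'|\le C|b_x(x,y)-b_x(x,y')|$ still holds.

Fix $i$ and $z\in N$. Put $x(t)=(1-t)x_i+tz$ and $\psi(t)=D(x(t),y_i)$. The function $\psi$ is Lipschitz. Let $t\in(0,1)$ be a point where it is differentiable, and let $y$ be a partner of $x(t)$. The function
$$\phi(s)=\psi(s)-D(x(s),y)=b(x(s),y)-b(x(s),y_i)+\text{const}$$
has $|\phi''|\le C$ and touches $\psi$ from below at $s=t$. By Taylor's formula and (5),
$$t\psi'(t)=t\phi'(t)\ge\phi(t)-\phi(0)-Ct^2=\psi(t)+D(x_i,y)-Ct^2\ge(1+\beta)\psi(t)-Ct^2 .$$
Thus $(t^{-1-\beta}\psi)'\ge-Ct^{-\beta}$ almost everywhere. Integrating from $t$ to $1$, and using that $D$ is bounded, we obtain
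$$0\le D(\cdot,y_i)\le Ct^{1+\beta}\quad\text{on }(1-t)x_i+tN,\qquad 0<t\le1.\tag{6}$$

Fix a closed ball $\overline B(p,2\rho)\subset N$. Since $Y$ is bounded, we may assume $|x_0-x_1|<\rho$. Let $|x_0-x_1|/\rho<t\le1$ and $m=(1-t)x_0+tp$. For both values of $i$, the set in (6) contains $\overline B(m,t\rho)$. On this ball the function
$$w=D(\cdot,y_0)-D(\cdot,y_1)=b(\cdot,y_1)-b(\cdot,y_0)+\text{const}$$
satisfies $|w|\le Ct^{1+\beta}$ and $|\nabla^2w|\le C$. Taylor's formula gives $t\rho\,|\nabla w(m)|\le Ct^{1+\beta}+Ct^2$. Hence
$$|y_0-y_1|\le C|\nabla w(m)|\le Ct^\beta .$$
Let $t\downarrow|x_0-x_1|/\rho$. ∎

## 5. Proof of the Theorem

We apply Proposition 3 twice, first with crude constants and then with universal ones. All neighbourhoods are relative to $X$ or $Y$. Fix $\bar x\in W$ and a cell $Z\subset W$ that is a neighbourhood of $\bar x$.

**Step 1. A crude constant.**

Let $(x_0,y_0),(x_1,y_1)\in\Gamma$ with $x_0\in Z$. Condition (a) holds with $M=e^{C_0(\operatorname{diam}X+\operatorname{diam}Y)}$. The set $E$ lies within distance $C\delta$ of $x_0$, where $C$ depends only on $b,X,Y$. We can therefore fix $\delta$, independently of the two pairs and of $h$, so that $E\subset W$. Then (b) holds with
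$$R=\Big(\frac{\max J}{\min J}\Big)^2\,\frac{\|f\|_{L^\infty(U)}\,\Lambda_2}{\lambda_1\lambda_2}.$$
Letting $h\downarrow2D(x_1,y_0)$ in Proposition 3, we obtain a constant $K>1$ such that
$$D(x_0,y_1)\le K\,D(x_1,y_0)\qquad\text{for all }(x_0,y_0),(x_1,y_1)\in\Gamma\text{ with }x_0\in Z.\tag{7}$$

**Step 2. The points $\bar x$ and $\bar y:=G(\bar x)$ have no partners except each other.**

Let $(x_0,y_0),(x_1,y_1)\in\Gamma$ with $x_0,x_1\in Z$. Applying (7) with $(x,y)$ as the first pair and $(x_i,y_i)$ as the second gives (5) for the cell $N=Z$. Applying it in the other order gives
$$D(x_i,y)\le K\,D(x,y_i)\qquad\text{for all }(x,y)\in\Gamma ,$$
which is the mirror version of (5) for the cell $Y$. Lemma 4 and its mirror version yield
$$|y_0-y_1|\le C|x_0-x_1|^{1/K},\qquad |x_0-x_1|\le C|y_0-y_1|^{1/K}.$$

By the first estimate, $\bar y$ is the only partner of $\bar x$. By the second, $\bar x$ is the only partner of $\bar y$ in $Z$. So $\bar x$ is an isolated point of the section $\{D(\cdot,\bar y)\le0\}$. This section is connected by Lemma 2, and therefore equals $\{\bar x\}$.

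Since $\bar x\in W$ was arbitrary, each point of $W$ has exactly one partner, and $G$ is injective on $W$.

**Step 3. The universal constant.**

Choose $\varepsilon>0$ so small that $X\cap B(\bar x,\varepsilon)\subset W$, that $e^{2C_0\varepsilon}\le2$, and that $J$ varies by a factor of at most $\sqrt2$ on the part of $X\times Y$ in $B(\bar x,\varepsilon)\times B(\bar y,\varepsilon)$.

By Step 2, $D(\cdot,\bar y)$ vanishes only at $\bar x$, and $D(\bar x,\cdot)$ vanishes only at $\bar y$. By compactness and continuity, there are $h_0>0$ and neighbourhoods $P\subset W$ of $\bar x$ and $Q$ of $\bar y$ such that:

- $D(x,y)>h_0$ whenever $y\in Q$ and $|x-\bar x|\ge\varepsilon$;
- $D(x,y)>6h_0$ whenever $x\in P$ and $|y-\bar y|\ge\varepsilon$;
- $D<h_0/2$ on $P\times Q$.

Take two pairs $(x_0,y_0),(x_1,y_1)\in\Gamma\cap(P\times Q)$ and $2D(x_1,y_0)<h\le h_0$. Choose $\delta=\frac13$ and $M=2$, so that $H=6h$ and $\tau=\frac1{48}$. Then $S\subset B(\bar x,\varepsilon)$ and $T\subset B(\bar y,\varepsilon)$. Hence (a) holds, and (b) holds with $R=2\omega$. The constant in Proposition 3 is now
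$$4n\omega\,3^n\,48^{n+1}=1/\alpha .$$
Letting $h\downarrow2D(x_1,y_0)$ gives
$$D(x_0,y_1)\le\alpha^{-1}D(x_1,y_0)\qquad\text{for all }(x_0,y_0),(x_1,y_1)\in\Gamma\cap(P\times Q).\tag{8}$$

**Step 4. Conclusion.**

By Step 2 and compactness of $\Gamma$, there are cells $N$ and $N'$, neighbourhoods of $\bar x$ and $\bar y$ respectively, such that every $(x,y)\in\Gamma$ with $x\in N$ or $y\in N'$ lies in $P\times Q$.

By (8) and Lemma 4, $G$ is $\alpha$-Hölder on $N$. Every point of $N'$ has a partner, which lies in $P\subset W$. So $N'\subset G(W)$. By (8) and the mirror version of Lemma 4, $(G|_W)^{-1}$ is $\alpha$-Hölder on $N'$.

Since $\bar x\in W$ was arbitrary, $G(W)$ is relatively open in $Y$, and both $G|_W$ and its inverse are locally $\alpha$-Hölder. ∎

Because $\nabla u(x)=b_x(x,G(x))$ almost everywhere, it also follows that $u\in C^{1,\alpha}_{\rm loc}(W\cap U)$.

## References

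[C1] L. A. Caffarelli, *The regularity of mappings with a convex potential*, J. Amer. Math. Soc. 5 (1992), 99–104.

[C2] L. A. Caffarelli, *Boundary regularity of maps with convex potentials*, Comm. Pure Appl. Math. 45 (1992), 1141–1151.

[CW] S. Chen and X.-J. Wang, *Strict convexity and $C^{1,\alpha}$ regularity of potential functions in optimal transportation under condition A3w*, J. Differential Equations 260 (2016), 1954–1974.

[FKM] A. Figalli, Y.-H. Kim and R. J. McCann, *Hölder continuity and injectivity of optimal maps*, Arch. Ration. Mech. Anal. 209 (2013), 747–795; arXiv:1107.1014.

[FM] L. Forzani and D. Maldonado, *Properties of the solutions to the Monge–Ampère equation*, Nonlinear Anal. 57 (2004), 815–829.

[GH] C. E. Gutiérrez and Q. Huang, *Geometric properties of the sections of solutions to the Monge–Ampère equation*, Trans. Amer. Math. Soc. 352 (2000), 4381–4396.

[GK] N. Guillen and J. Kitagawa, *On the local geometry of maps with c-convex potentials*, Calc. Var. Partial Differential Equations 52 (2015), 345–387; arXiv:1212.4865.

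[HW] Y. Hong and F. Wang, *Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition*, arXiv:2611.24027.

[JS] Y. Jhaveri and O. Savin, *On the regularity of optimal transports between degenerate densities*, Arch. Ration. Mech. Anal. 245 (2022), 819–861; arXiv:2105.04312.

[KM] Y.-H. Kim and R. J. McCann, *Continuity, curvature, and the general covariance of optimal transportation*, J. Eur. Math. Soc. 12 (2010), 1009–1040.

[Li] J. Liu, *Hölder regularity of optimal mappings in optimal transportation*, Calc. Var. Partial Differential Equations 34 (2009), 435–451.

[Lo] G. Loeper, *On the regularity of solutions of optimal transportation problems*, Acta Math. 202 (2009), 241–283.

[MTW] X.-N. Ma, N. S. Trudinger and X.-J. Wang, *Regularity of potential functions of the optimal transportation problem*, Arch. Ration. Mech. Anal. 177 (2005), 151–183.

[O] OpenAI, *Uniform bi-Hölder transport from weak MTW*, preprint (2026), github.com/openai/math.

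[R] C. Rankin, *Strict g-convexity for generated Jacobian equations with applications to global regularity*, arXiv:2111.00448.

[TW] N. S. Trudinger and X.-J. Wang, *On the second boundary value problem for Monge–Ampère type equations and optimal transportation*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009), 143–174.

[Ve] J. Vétois, *Continuity and injectivity of optimal maps*, Calc. Var. Partial Differential Equations 52 (2015), 587–607.

[Vi] C. Villani, *Optimal Transport: Old and New*, Grundlehren Math. Wiss. 338, Springer, 2009.
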